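# The Sample Complexity of Continual Private Synthetic Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bun, Gaboardi, Neunhoeffer and Zhang introduced the continual release of differentially private synthetic data from longitudinal studies, and solved the problem for two special query classes. We determine how many individuals are needed in general. For a study with $T$ binary waves and constant accuracy, the answer is $2^{\Theta(T/\log T)}$ for worst-case families of polynomially many counting queries, and the lower bound holds for a constant number of queries. For marginals of any fixed order at least two, at sufficiently small constant error, the answer is $2^{\Theta(\sqrt T)}$. All bounds are unconditional.

## 1. The problem and the results

We use the model of [BGNZ24]. A dataset $D$ has $n$ rows in $\{0,1\}^T$. At time $t$, a *synthesizer* receives column $t$ of $D$ and irrevocably releases column $t$ of a synthetic dataset $\hat D$. It may choose the number of synthetic rows at the start. It is $(\varepsilon,\delta)$-DP if its whole output is differentially private under replacement of one row of $D$. We write $\varepsilon$-DP when $\delta=0$.

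A *query* is a function $q:\{0,1\}^T\to[0,1]$, and $q(D)$ is its average over the rows. Queries that depend only on a prefix express accuracy at intermediate times. The synthesizer is *$\alpha$-accurate for $Q$* if, for every $D$, with probability at least $2/3$,
$$\max_{q\in Q}|q(D)-q(\hat D)|\le\alpha .$$
A *$w$-way marginal* is a conjunction of at most $w$ literals.

### Previous results

- [BGNZ24] give synthesizers for two classes: cumulative counts, and histograms of short time windows. Their noisy-histogram method, applied to full prefixes, handles arbitrary queries with $n=2^{O(T)}$.
- The known lower bounds come from one-shot query release. For fixed-order marginals they are $\tilde\Omega(\sqrt T)$ under approximate DP [BUV14] and $\Omega(T)$ under pure DP [HT10].
- One-shot synthetic data needs only $O(T\log|Q|)$ rows at constant $\alpha,\varepsilon$ [BLR08]. Its known hardness is computational and rests on cryptographic assumptions [DNRRV09, UV11].

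Work on continual counting [BDL26, HL26] and on synthetic data with arriving *rows* [HVZ24] does not require synthetic individuals to persist. I know of no earlier superpolynomial lower bound in this model for polynomially many queries. I also know of no earlier $2^{o(T)}$ upper bound at arbitrarily small constant error, even for two-way marginals.

### New results

**Theorem 1 (general queries).** For every $\alpha\in(0,1)$ there are $C,c>0$ such that the following hold for all large $T$.

(a) For every finite $Q$ and $\varepsilon\le1$, an $\varepsilon$-DP $\alpha$-accurate synthesizer exists whenever
$$n\ge 2^{CT/\log T}\,\ln^2(2|Q|)/\varepsilon .$$

(b) There is a family of at most $C$ Boolean queries for which every $(1,\delta)$-DP $\alpha$-accurate synthesizer has $n\ge c\min\{2^{cT/\log T},1/\delta\}$.

**Theorem 2 (marginals).** The following hold for all large $T$.

(a) For fixed $w$ and $\alpha$, and any $\varepsilon\le 1$, an $\varepsilon$-DP synthesizer that is $\alpha$-accurate for all $w$-way marginals exists whenever $n\ge2^{C_{w,\alpha}\sqrt T}/\varepsilon$.

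(b) There are absolute constants $\alpha_0,c>0$ such that every $(1,\delta)$-DP synthesizer that is $\alpha_0$-accurate for two-way marginals has $n\ge c\min\{2^{c\sqrt T},1/\delta\}$.

The queries in Theorem 1(b) need only $O(1)$ individuals for continual numerical answers, and also for one-shot synthetic data. The entire cost therefore comes from making synthetic individuals persist.

The upper bounds use the minimax theorem and are not computationally efficient. I do not optimize $\alpha_0$ or the dependence on $\alpha$.

## 2. Lower bounds

Ullman and Vadhan [UV11] put PCPs into the rows of a dataset. We put interactive proofs into the rows, so that the passage of time replaces their cryptographic assumption.

### 2.1 Synthetic rows are provers

Draw $x_1,\dots,x_n$ independently and uniformly from $\{0,1\}^d$, and let $f$ be the indicator of this set. We consider protocols for the claim $f(x)=1$ with fixed message lengths. The prover's first message encodes $x$. The verifier's messages depend only on $f$ and its public coins.

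Draw the coins once. Let row $i$ of $D$ consist of the honest prover's messages on $x_i$, padded with zeros. Thus $D$ is fixed before the synthesizer runs.

Pick a uniformly random synthetic row. Each of its messages is produced independently of the verifier's later coins. It is therefore a legitimate prover, and soundness applies to it.

Let $\hat x$ be decoded from its first message. This string depends only on the initial columns, which encode the $x_i$. Replacing $x_i$ by an independent string and using $(1,\delta)$-DP gives $\Pr[\hat x=x_i]\le e2^{-d}+\delta$. Hence
$$\Pr[f(\hat x)=1]\le n(e2^{-d}+\delta).\tag{1}$$
It remains to show that accuracy makes the left side a positive constant.

### 2.2 Proof of Theorem 1(b)

We use a folding version of sumcheck [LFKN92]. Its use for an arbitrary function known to the verifier is familiar from [Raz05, AW09]. Let $\eta=(1-\alpha)/6$, and let $\mathbb F$ be a binary field with $d/\eta\le|\mathbb F|<2d/\eta$.

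**Folding.** The prover sends $x$. Set $f_d=f$ and $y_d=1$. For $j=d,\dots,1$:

1. The prover sends $m_0,m_1\in\mathbb F$. Honestly, $m_b=f_j(x_{<j}b)$.
2. The verifier sends uniform $a_0,a_1\in\mathbb F$.
3. Define $f_{j-1}(u)=\sum_ba_bf_j(ub)$ and $y_{j-1}=\sum_ba_bm_b$.

The checks are $m_{x_j}=y_j$ in each round, and $y_0=f_0$. If $y_j\ne f_j(x_{\le j})$ and round $j$ passes its check, then $(m_0,m_1)$ is not the honest pair. The next claim is then true with probability $1/|\mathbb F|$. So the soundness error is at most $\eta$.

**Reducing the number of queries.** The checks depend only on the row and on a string $w_0$ of length $O(d\log d)$ listing the coins and $f_0$. Fix a large constant $\ell_0\ge2/\eta$. While $|w_i|>\ell_0$, do the following:

1. The prover sends $\hat w_i$, honestly equal to $w_i$.
2. The verifier picks a uniform $p\in\mathrm{GF}(2^{\lceil2\log_2|w_i|\rceil})$ and sets $w_{i+1}=(p,w_i(p))$, reading $w_i$ as a polynomial over $\mathrm{GF}(2)$.

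The lengths at least halve, so we reach some $w_r$ of length at most $\ell_0$.

For each string $w$ of that length, define a Boolean query $q_w$. It sets $\hat w_r=w$, checks that every $\hat w_{i+1}=(p,v)$ satisfies $\hat w_i(p)=v$, and runs the folding checks using $\hat w_0$. There are at most $2^{\ell_0}$ queries, and they do not depend on $f$.

If $q_{w_r}$ accepts and $\hat w_0\ne w_0$, then some $\hat w_i\neq w_i$ has the same fingerprint as $w_i$. This has probability at most $\sum_{i<r}1/|w_i|\le\eta$.

Since $q_{w_r}(D)=1$, a random synthetic row is accepted with probability at least $\frac23(1-\alpha)=4\eta$. Hence $\Pr[f(\hat x)=1]\ge2\eta$. The rows have length $O(d\log d)$, so (1) finishes the proof. ∎

### 2.3 Proof of Theorem 2(b)

A test that reads two bits cannot stop a prover from retroactively changing a few messages, a difficulty that also arises in [CFLS97]. We first give a protocol of length $O(d^2)$ that tolerates such changes.

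Let $\mathbb F=\mathrm{GF}(2^{24})$ and $m=4d$. We maintain functions $F_{j,s}:\{0,1\}^j\to\mathbb F$ and claimed values $y_{j,s}$, for $0\le j\le d$ and $0\le s\le m$. Set $F_{d,0}=f$ and $y_{d,0}=1$. All other functions and claims with $j=d$ or $s=0$ are zero.

Round $t=1,\dots,m$ treats all levels $j=1,\dots,d$ at once.

1. The verifier sends a uniform $c_t\in\mathbb F^t$. Put $H_{j,t}=\sum_{s<t}c_{t,s}F_{j,s}$.
2. The prover sends $M_t\in\mathbb F^{2d}$. Honestly, $M_t(j,b)=H_{j,t}(x_{<j}b)$.
3. The verifier sends a uniform $a_t\in\mathbb F^2$. Put
$$F_{j-1,t}(u)=\sum_ba_{t,b}H_{j,t}(ub),\qquad y_{j-1,t}=\sum_ba_{t,b}M_t(j,b).$$

Call the matrix $M$ *valid* if, for all $j,t\ge1$,
$$M_t(j,x_j)=\sum_{s<t}c_{t,s}y_{j,s}\qquad\text{and}\qquad y_{0,t}=F_{0,t}.\tag{2}$$
If $f(x)=1$, the honest matrix is valid.

**Lemma 3.** If $f(x)=0$, then for every prover, except with probability $2^{-10}$, no valid matrix agrees with $M$ in at least $3m/4$ rows.

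*Proof.* Suppose $M'$ is such a matrix, with claims $y'$. Call round $t$ *exceptional* if $M'_t\ne M_t$. For $1\le t\le m+1$, let $j_t$ be the least $j$ such that $y'_{j,s}\ne F_{j,s}(x_{\le j})$ for some $s<t$. Then
$$d=j_1\ge\dots\ge j_{m+1}\ge1 .$$
So at least $m-d-m/4=m/2$ nonexceptional rounds *stall*, meaning $j_{t+1}=j_t$.

Let $e_s$ be the error of the claim $y'_{j_{s+1},s}$. The errors at level $j_t$ before round $t$ form the nonzero vector
$$V_t=\big(e_s\mathbf 1[j_{s+1}=j_t]\big)_{s<t}.$$

A *pattern* specifies the exceptional rounds, the sequence $(j_t)$, and $e_s$ for each exceptional $s$. There are at most $8^m|\mathbb F|^{m/4}$ patterns. Fix one. Each remaining $e_s$ can be computed from the actual interaction through round $s$. Hence $V_t$ is determined before round $t$.

By (2), in a nonexceptional stalled round we have $V_t\ne0$ and one of the following:

- $\langle c_t,V_t\rangle=0$;
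- the pair $\big(M_t(j_t,b)-H_{j_t,t}(x_{<j_t}b)\big)_b$ is nonzero and orthogonal to $a_t$.

Given the past, this has probability at most $2/|\mathbb F|$. A union bound over patterns gives
$$8^m|\mathbb F|^{m/4}(2/|\mathbb F|)^{m/2}=2^{-5m/2}\le 2^{-10}.\qquad∎$$

We use two published results.

**Codes [Spi96].** There are systematic linear codes $\mathrm{Enc}:\mathbb F^m\to\mathbb F^{O(m)}$ with constant relative distance and encoding circuits of size $O(m)$. (Apply the binary code to each bit plane.) Write the distance as $25\tau$. Let $\mathrm{Dec}$ be nearest-codeword decoding, and pad shorter messages with zeros.

**Assignment testers [BS08, Din07].** There is a constant $\kappa>0$ with the following property. For each circuit of size $s$ there is a list of clauses of width at most two, on its input $X$ and $s\,\mathrm{polylog}\,s$ auxiliary bits, such that:

- every accepted $X$ has an extension satisfying a $7/10$ fraction of the clauses;
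- every assignment satisfies at most a $7/10-\kappa\,\mathrm{dist}(X,\text{accepted inputs})$ fraction.

Here distance is relative, and equals $1$ if no input is accepted. This is Dinur's short assignment tester, followed by conversion to 3-CNF and the ten-clause gadget of [GJS76].

**The full protocol.** Steps 3 and 4 are a tensor-code test as in [RVW13, AHIV17].

1. The prover sends $\mathrm{Enc}(x)$.
2. The $m$ rounds above are run, with the prover sending $U_t=\mathrm{Enc}(M_t)$.
3. The prover sends the encoding of every column of the matrix $U$.
4. The verifier sends a uniform $\lambda\in\mathbb F^m$. Summing (2) over $t$ with weights $\lambda_t$ gives $d+1$ *batched equations*. These involve $M$ only through five vectors $v_h=\sum_t\lambda^h_tM_t$, whose coefficients are
$$\lambda_t,\qquad \lambda_ta_{t,b},\qquad a_{t,b}\sum_{t'>t}\lambda_{t'}c_{t',t}\qquad(b=0,1).$$
The prover sends each $\mathrm{Enc}(v_h)$.
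5. The verifier picks $\lceil5/\tau\rceil$ independent random columns. For each chosen column $i$, the prover sends the auxiliary bits for the following circuit.

The circuit reads message 1, column $i$ of $U$, the encoding of that column, and message 4. It checks that:

- the encodings are correct and $x$ is Boolean;
- the batched equations hold;
- $\mathrm{Enc}(v_h)_i=\sum_t\lambda_t^hU_{t,i}$ for each $h$.

It has size $O(d)$. The prover therefore sends $O(d^2)$ bits in total.

A row's *score* is its fraction of satisfied clauses, averaged over the chosen columns. No score exceeds $7/10$, and honest rows attain it.

**Soundness.** Suppose $f(\hat x)\neq1$. Decode message 3 column by column to get a matrix $U'$. Decode message 4 to get the $v_h$. Put $M_t=\mathrm{Dec}(U_t)$ and $M'_t=\mathrm{Dec}(U'_t)$. Both $U'$ and $M'$ are determined before $\lambda$.

Call column $i$ *good* if:

- $U$ and $U'$ are $\tau$-close in column $i$;
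- $\mathrm{Enc}(v_h)_i=\sum_t\lambda^h_tU'_{t,i}$ for all $h$;
- $\hat x$ is Boolean and the batched equations hold.

For any other column, the circuit's input is $\Omega(1)$-far from every accepted input. We bound the probability that at least a $1-\tau$ fraction of columns are good.

First suppose some vector in the row space of $U'$ is more than $2\tau$-far from the code. Each line in that direction has at most one point that is $\tau$-close to the code. So $\lambda^\top U'$ is $\tau$-close with probability at most $1/|\mathbb F|$, which bounds the probability in this case.

Otherwise $\mathrm{Dec}$ is linear on the row space, because $6\tau<25\tau$. Suppose a $1-\tau$ fraction of columns are good. Then $v_h=\sum_t\lambda_t^hM'_t$. Moreover, $U$ and $U'$ differ in at most a $2\tau$ fraction of entries. So at least $3m/4$ rows $U_t$ are $8\tau$-close to $U'_t$, and for these rows $M_t=M'_t$. By Lemma 3, the probability that this happens with $M'$ valid is at most $2^{-10}$. An invalid $M'$ satisfies the batched equations with probability at most $1/|\mathbb F|$.

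If more than a $\tau$ fraction of columns are not good, step 5 misses them with probability at most $e^{-5}$. Thus, with probability at least $0.98$, the score is at most $7/10-\gamma$, where $\gamma>0$ is absolute.

**Conclusion.** Each clause is the complement of a two-way marginal. Take $\alpha_0=\gamma/10$. On an accurate run, the mean synthetic score is at least $7/10-\alpha_0$, so at most a tenth of the rows score at most $7/10-\gamma$. Therefore
$$0.98\,\Pr[f(\hat x)\ne1]\le\tfrac13+\tfrac1{10}.$$
This gives $\Pr[f(\hat x)=1]\ge1/2$. Apply (1) with $d=\Omega(\sqrt T)$. ∎

## 3. Tools for the upper bounds

Entropies are in nats. We write $z^{\le t}$ for a prefix, $\mu_D$ for the empirical distribution of $D$, and $\partial$ for the map on measures that forgets the last bit. Conditional distributions given null events are taken to be uniform.

### 3.1 Sampling one row under a prior

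A *sampler* is a synthesizer that outputs one row. Let $\nu_D$ be the law of that row. The $\varepsilon_0$-DP samplers form a compact convex set.

Suppose that, for every prior on pairs $(D,q)$ with $q\in\pm Q$, some $\varepsilon_0$-DP sampler satisfies
$$\mathbb E\langle\nu_D-\mu_D,q\rangle\le\alpha/2.\tag{3}$$
By the minimax theorem, one sampler then has bias at most $\alpha/2$ for all $D$ and $q$. Run $m=\lceil2\alpha^{-2}\ln(6|Q|)\rceil$ independent copies. By Hoeffding's inequality and composition, the result is $\alpha$-accurate and $m\varepsilon_0$-DP.

So we fix a prior, put $\varepsilon_0=\varepsilon/m$, and aim for (3).

### 3.2 Tests with bounded information

The *size* of a random variable is the natural logarithm of its number of values. For a random signed measure $\xi$ on a finite set, define
$$\|\xi\|_{K|G}=\sup_{\mathrm{size}(Y)\le K}\mathbb E\,\big\|\mathbb E[\xi\mid G,Y]\big\|_1 .$$
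We omit $G$ when it is trivial.

Equivalently, this is the supremum of $\mathbb E\max_{y\le e^K}\langle\xi,f_{G,y}\rangle$ over families of $[-1,1]$-valued functions. Hence $Y$ can be taken to be a function of $(\xi,G)$, and extending the probability space does not change the value.

This seminorm is at most $\mathbb E\|\xi\|_1$. The following facts are immediate from the two descriptions, and we use them throughout.

- $\|\xi\|_K\le\|\xi\|_{K|G}\le\|\xi\|_{K+\mathrm{size}(G)}$.
- A linear $\ell_1$-contraction determined by $G$ does not increase $\|\cdot\|_{K|G}$.
- Conditional expectation does not increase $\|\cdot\|_K$.

### 3.3 Panels

Let $y,y_1,y_2,\dots$ be rows over a finite alphabet that are i.i.d. given a random variable $W$. The *panel* $G_t^k$ consists of $y_1^{\le t},\dots,y_k^{\le t}$, optionally with the first $t$ terms of a side sequence determined by $W$.

Call $k$ *log-uniform of width* $d\ge1$ if $k=\lfloor k_0e^X\rfloor$, where $k_0\geq1$ and $X$ is uniform on $[0,d]$. Then $\Pr[k=j]\le1/(jd)$.

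The next lemma bounds what the panel's future reveals about a fresh row's past. Its first step is a form of Han's inequality [Han78].

**Lemma 4.** Fix times $s<s'$, and put
$$A(k)=\sum_{t=s}^{s'-1}I(y^{\le t};G^k_{t+1}\mid G^k_t),\qquad B(k)=\sum_{t=s+1}^{s'}H(y^t\mid y^{<t},G_t^k),\qquad \gamma(k)=\frac{H(G_{s'}^k\mid G_s^k)}k .$$
Then $B(k)\le\gamma(k+1)$ and $A(k)\le k(\gamma(k)-\gamma(k+1))$. In particular, $\gamma$ is nonincreasing. If $k\in[k_-,k_+]$ is log-uniform of width $d$, then
$$\mathbb E_kA(k)\le\big(\gamma(k_-)-\gamma(k_++1)\big)/d .$$

*Proof.* Apply the chain rule to the $k+1$ new entries at time $t$. Then condition each entry on all the others and on the side sequence through time $t$. By symmetry,
$$H(G^{k+1}_t\mid G^{k+1}_{t-1})\ge(k+1)H(y^t\mid y^{<t},G_t^k).$$
Summing over $t$ gives the first inequality. Expanding the mutual informations gives
$$A(k)=B(k)+H(y^{\le s}\mid G_s^k)-H(y^{\le s'}\mid G_{s'}^k)=B(k)+k\gamma(k)-(k+1)\gamma(k+1).$$
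This proves the second inequality. The last one follows by telescoping. ∎

We also need a uniform version of the pinning lemma [Mon08, RT12].

**Lemma 5.** Let $\theta$ be the law of $y^{\le t}$ given $W$, and let $H_0\ge\max\{1,H(y)\}$. If $k$ is log-uniform and always at least $\eta^{-2}$, then
$$\mathbb E_k\,\big\|\theta-\mathbb E[\theta\mid G_t^k]\big\|_{\eta^4k\,|\,G_t^k}\le3\eta\sqrt{H_0}.$$

*Proof.* Put $h(k)=H(y^{\le t}\mid G_t^k)$ and $j=\lceil\eta^2k\rceil$. Let $Y$ be a function of $(W,G^k_t)$ of size at most $\eta^4k$. Considering $j$ fresh rows gives
$$jH(y^{\le t}\mid G_t^k,Y)\ge H(G_t^{k+j}\mid G_t^k)-H(Y)\ge j\,h(k+j)-\eta^4k .$$
Hence $I(y^{\le t};Y\mid G_t^k)\le h(k)-h(k+j)+\eta^2$.

For each integer $i$ we have $\Pr[k\le i<k+j]\le2\eta^2$. The decrements $h(i)-h(i+1)$ are nonnegative and sum to at most $H_0$. So the bound on the mutual information has mean at most $3\eta^2H_0$. Apply Pinsker's and Jensen's inequalities. ∎

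## 4. Proof of Theorem 1(a)

A *reference* $r$ is a sequence of kernels $r_t(b\mid u)\ge1/(2T)$, where $u\in\{0,1\}^{t-1}$ and $b\in\{0,1\}$. Write $r(u)$ for the product of the kernels along a string $u$. Put
$$\Lambda=T^{0.8},\qquad\kappa=\alpha/10^4,\qquad\Delta=\kappa\Lambda\ln T .$$

The main step is an online analogue of the dense model theorem [RTTV08].

**Proposition 6.** Let rows $z_1,\dots,z_N\in\{0,1\}^T$ and a reference $r$ be adapted to a filtration $(\mathcal W_t)$ on a finite probability space. Suppose $K\ge\max\{1,\mathrm{size}(r)\}$, $N\ge Ke^\Lambda$, and
$$\mathbb E\Big[-\frac1N\sum_i\ln r(z_i)\Big]\le\frac{H(z_1,\dots,z_N)}N+\Delta.\tag{4}$$
Then, for large $T$, a row can be generated online so that its law $\nu$ given $\mathcal W_T$ satisfies
$$\nu\le e^{T^{0.96}}r\qquad\text{and}\qquad\|\nu-\mu\|_K\le3\alpha ,$$
where $\mu$ is the empirical distribution of the $z_i$.

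### 4.1 The proposition implies the theorem

Draw $D$ from the prior, and draw $z_1,z_2,\dots$ independently from $\mu_D$. By Lemma 4, $g(k)=H(z_1,\dots,z_k)/k$ is nonincreasing. It lies in $[0,T]$.

Put $k_j=\lceil\ln(2|Q|)\rceil\lceil e^{2\Lambda}\rceil^j$. Some $j\le\lceil2T/\Delta\rceil$ has $g(k_j)-g(k_{j+1})\le\Delta/2$. Set
$$k=k_j,\qquad K=kT^2,\qquad N=k_{j+1}\le2^{O(T/\log T)}\ln(2|Q|).$$

**Learning a reference privately.** At time $t$, each possible value of a $k$-row panel defines a posterior kernel $\Pr[z^t=\cdot\mid z^{<t},G_t^k]$. Mix it with the uniform kernel, giving the latter weight $1/T$. This yields at most $2^{kT}$ candidates.

Select $r_t$ by the exponential mechanism [MT07], with privacy parameter $\varepsilon_0/(2T)$, to minimize the average log loss on $D$. This score has sensitivity at most $\ln(2T)/n$. If $n\ge T^5k/\varepsilon_0$, the expected excess loss is at most $1/T$ per step.

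The best candidate is at least as good as the one given by a random panel. So the total expected loss is at most
$$B(k)+3\le g(k)+3\le g(N)+\Delta .$$
Also $\mathrm{size}(r)\le K$. Proposition 6 therefore applies to $r$ and $N$ fresh rows drawn from $D$.

**The sampler.** With probability $1-\alpha$, use the procedure of Proposition 6. Otherwise sample from $r$. If the procedure meets a history of prior probability zero, continue using $r$. Then $\nu\le e^{T^{0.96}}r$ on every input.

Taking $Y=q$ shows that the bias in (3) is at most $4\alpha$. We may rescale $\alpha$.

For privacy, fix $r$. Replacing a row of $D$ changes the law of the $N$ sampled rows by at most $N/n$ in total variation. It therefore changes the probability of an output $z$ by at most $(N/n)e^{T^{0.96}}r(z)$. That probability is at least $\alpha r(z)$. So the sampler is $\varepsilon_0$-DP once $n\ge2Ne^{T^{0.96}}/(\alpha\varepsilon_0)$. This proves Theorem 1(a).

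### 4.2 Proof of Proposition 6

We imitate a fresh row using posterior probabilities given a panel. This may succeed only with probability $T^{-0.05}$. We show that failed rows can be handed to a much smaller panel and tried again.

**Scales.** Let $I$ be an independent uniform index in $[N]$, and put $z=z_I$. Let $\mathcal E(K')$ be the infimum of $H(z\mid Y)$ over randomized functions $Y$ of $(z_1,\dots,z_N)$ of size at most $K'$.

Taking $Y=r$ gives $\mathcal E(K)\le\mathbb E[-\ln r(z)]$. Subadditivity of entropy gives
$$\mathcal E(N)\ge H(z_1,\dots,z_N)/N-1.\tag{5}$$
So $\mathcal E$ drops by at most $\Delta+1$ between $K$ and $Ke^\Lambda$.

Put $R=\lceil T^{0.1}\rceil$ and $\omega=\Lambda/(2R)$. Split $[K,Ke^\Lambda]$ into $2R$ windows $[K_-,K_+]$ with $K_+=e^\omega K_-$. At least $R$ of them satisfy
$$\mathcal E(K_-)-\mathcal E(K_+)\le(\Delta+1)/R.\tag{6}$$
We use $R$ such windows, from largest to smallest. Let $\zeta=e^{-T^{0.2}}$.

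**States.** A *state* has two parts.

The first is an online procedure that may abandon its row. It is described by adapted nonnegative measures $\nu_t$ on $\{0,1\}^t$, where $\nu_0$ has mass one. The mass abandoned at time $t$ is $s_t=\nu_{t-1}-\partial\nu_t\ge0$. The state has *density $M$* if $\nu_t\le Mr$ for all $t$.

The second is a family of adapted weights $w_t(i)\in[0,1]$. They describe the real mass still owed:
$$o_t=\frac1N\sum_iw_t(i)\,\delta_{z_i^{\le t}},\qquad o_0=0 .$$
The *debt* is $\beta=\mathbb E\|o_T\|_1$. The *error at level $K'$* is the largest $\|\cdot\|_{K'}$ norm among
$$\partial o_t-o_{t-1}-s_t\quad(1\le t\le T),\qquad\nu_T+o_T-\mu.\tag{7}$$

Initially we abandon everything at time $1$ and set all weights to $1$. This state has error $0$, debt $1$ and density $1$.

**Claim.** Take a window satisfying (6). Suppose a state has debt $\beta>\alpha$, density $M$, and error $\epsilon\le\sqrt\zeta$ at level $K_+$. After adding randomness generated online, there is a state with:

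- debt at most $(1-T^{-0.05})\beta$;
- density at most $3T^2e^{T^{0.85}}M$;
- error at most $T^{O(1)}(\epsilon+\zeta)$ at level $K_-$.

The claim implies the proposition. Over $R$ applications, the error stays below $T^{O(R)}\zeta\le\sqrt\zeta$, and the debt falls to at most $\alpha$. We then complete abandoned rows using $r$. Their expected mass is at most $\alpha+\sqrt\zeta$, so $\|\nu-\mu\|_K\le3\alpha$. Completion multiplies the density by at most $T+1$, leaving it below $e^{T^{0.96}}$. Finally, average over the added randomness.

We now prove the claim. Write $\approx$ for a difference of norm at most $T^{O(1)}(\epsilon+\zeta)$, and put $K_*=e^{3\omega/4}K_-$.

**Step 1: label the debt by abandonment time.** We construct successively finer adapted partitions $\Pi_t$, and $\Pi_t$-measurable functions $\psi_t:\{0,1\}^{t-1}\to[0,1]$, such that
$$\|s_t-\psi_t(o_{t-1}+s_t)\|_{K_*|\Pi_t}\le\zeta.\tag{8}$$
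Take $\psi_1=1$ and $\Pi_1$ trivial.

For $t>1$ we use the energy increment argument of weak regularity [FK99]. Weight each pair (outcome, $u$) by the outcome's probability times $(o_{t-1}+s_t)(u)$. The total weight is at most $2$. Starting from $\Pi=\Pi_{t-1}$, let $\psi$ be the conditional mean of $s_t/(o_{t-1}+s_t)$ given $(\Pi,u)$.

If (8) fails, refine $\Pi$ by a witnessing $Y$, which can be taken $\mathcal W_t$-measurable. By Cauchy–Schwarz, $\|\psi\|_2^2$ increases by at least $\zeta^2/2$. Since $\|\psi\|_2^2\le2$, there are at most $4/\zeta^2$ refinements. Hence $\mathrm{size}(\Pi_T)+K_*\le K_+$.

Combining (7) and (8) gives, in $\|\cdot\|_{K_*|\Pi_t}$,
$$\psi_t\,\partial o_t\approx s_t,\qquad(1-\psi_t)\,\partial o_t\approx o_{t-1}.\tag{9}$$

Put $\phi_{a,t}=\psi_a\prod_{a<j\le t}(1-\psi_j)$, evaluating each factor on the appropriate prefix. Give the row $z$ a label $\sigma\in[T]\cup\{\infty\}$ with
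$$\Pr[\sigma=a\mid I,\mathcal W_T]=w_T(I)\,\phi_{a,T}(z)\qquad(a\le T).$$
Since $\psi_1=1$, we have $\sum_a\phi_{a,T}=1$. Thus $\Pr[\sigma<\infty]=\beta$.

Define
$$\lambda_{a,t}(u)=\Pr[\sigma=a,\ z^{\le t}=u\mid\mathcal W_T],\qquad\bar\lambda_{a,t}=\mathbb E[\lambda_{a,t}\mid\mathcal W_t].$$
We have $\lambda_{a,T}=\phi_{a,T}o_T$. Backward induction using (9) gives $\lambda_{a,t}\approx\phi_{a,t}o_t$ for $t\ge a$. The right side is $\mathcal W_t$-measurable. Therefore, in $\|\cdot\|_{K_*}$,
$$\lambda_{a,t}\approx\bar\lambda_{a,t}\quad(t\ge a),\qquad\lambda_{a,a-1}\approx s_a.\tag{10}$$

**Step 2: replace labels by online marks.** The label can depend on the future, so a panel cannot reveal it. Put $p_t(a\mid i)=\Pr[\sigma=a\mid I=i,\mathcal W_t]$.

A *marked row* is $y=(z^t,m^t)_{t\le T}$, where $m^t$ has law $p_t(\cdot\mid I)$ and is generated from $m^{t-1}$ by a maximal coupling. Marked rows can be generated online. Given $\mathcal W_T$, the law of $(m^t,z^{\le t})$ is $\bar\lambda_{\cdot,t}$.

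The quantities $I(\sigma;\mathcal W_t\mid I,\mathcal W_{t-1})$ sum to at most $\ln(T+1)$. By Pinsker and Cauchy–Schwarz, the mark changes at most $\sqrt{T\ln(T+1)}$ times in expectation. Listing the changes shows that
$$H(m^1,\dots,m^T)=O(\sqrt T\ln^{3/2}T)\le T^{0.6}.$$

**Step 3: choose a panel.** Let $G_t^k$ consist of $r_1,\dots,r_t$ and the prefixes of $k$ conditionally independent marked rows. Take $k$ log-uniform of width $\omega/4$, with $k_0=e^{\omega/4}K_-$. Then $\mathrm{size}(G_T^k)+K_-\le K_*$.

Apply Lemma 4 to the whole time interval. For any $Y$ allowed in the definition of $\mathcal E(K_-)$,
$$H(G_T^k)\le K+K_-+k\big(H(z\mid Y)+T^{0.6}\big).$$
So $\gamma(k_-)\le\mathcal E(K_-)+T^{0.6}+1$. In the other direction,
$$\gamma(k_++1)\ge B(k_+)\ge H(z\mid G_T^{k_+})\ge\mathcal E(K_+).$$
By (6), $\mathbb E_kA(k)\le9\kappa\ln T$.

Also apply Lemma 5 at every time, with $\eta=\zeta^2$. By Markov's inequality, we can fix $k$ so that $A(k)\le27\kappa\ln T$ and all $T$ pinning errors are at most $\zeta$. Write $G_t=G_t^k$, and add this panel to the filtration. Since $\eta^4k\ge K_-$, (10) now gives
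$$\bar\lambda_{a,t}\approx\lambda_{a,t}\approx\mathbb E[\lambda_{a,t}\mid G_t]\quad\text{in }\|\cdot\|_{K_-|G_t}\qquad(a\le t).\tag{11}$$

**Step 4: revive abandoned rows.** Take $(\sigma,z)$ conditionally independent of the panel given the old $\mathcal W_T$. For $t\ge a$ and $u\in\{0,1\}^{t-1}$, define
$$C_t(b\mid a,u)=\Pr[z^t=b\mid\sigma=a,\ z^{<t}=u,\ G_t],$$
$$L_t(a,u)=\frac{\Pr[\sigma=a,\ z^{<a}=u^{<a}\mid G_t]\ \prod_{j=a}^{t-1}C_j}{\Pr[\sigma=a,\ z^{<t}=u\mid G_t]},\qquad J_t(a,u)=\prod_{j=a}^{t-1}\frac{C_j}{r_j}.$$
Kernels are evaluated along $u$, and $L_t=\infty$ if its denominator vanishes.

Let $\chi_t$ be the indicator that $L_j\le8$ and $J_j\le e^{T^{0.85}}$ for all $a\le j\le t$. Put $\rho_t=\chi_tL_t/8\in[0,1]$, with $\rho_t=0$ when $\chi_t=0$.

Revive a row abandoned at time $a$ with probability $1/8$. Extend it using the kernels $C_t(\cdot\mid a,\cdot)$ while $\chi_t=1$, and otherwise abandon it again. At time $t$ these rows have measure
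$$\pi_{a,t}=\tfrac18\chi_t\,C_t\cdots C_a\,s_a .$$
The operator applied to $s_a$ is a contraction determined by $G_t$. By (10) and (11), we may replace $s_a$ by $\mathbb E[\lambda_{a,a-1}\mid G_t]$. The definition of $L_t$ then gives
$$\pi_{a,t}\approx\rho_t\,\mathbb E[\lambda_{a,t}\mid G_t]\approx\rho_t\bar\lambda_{a,t}.\tag{12}$$

Put $\pi_t=\sum_{a\le t}\pi_{a,t}$. The new state is
$$\nu'_t=\nu_t+\pi_t,\qquad w'_t(i)=\sum_{a\le t}p_t(a\mid i)\big(1-\rho_t(a,z_i^{<t})\big).$$
By (11) and (12), $o'_t\approx\sum_{a\le t}\lambda_{a,t}-\pi_t$ at level $K_-$. Hence
$$\partial o'_t-o'_{t-1}\approx s_t+\pi_{t-1}-\partial\pi_t=s'_t,\qquad\nu'_T+o'_T\approx\nu_T+o_T\approx\mu .$$
This is the error bound.

The density bound follows from $s_a\le Mr$, the cutoff on $J_t$, and $C_t/r_t\le2T$.

**Step 5: enough revived rows finish.** Let $\Pr'$ and $\mathbb E'$ denote conditioning on $\sigma<\infty$. Evaluate $L_t$, $J_t$ and $\rho_t$ at $(\sigma,z^{<t})$. The new debt is $\beta(1-\mathbb E'\rho_T)$. We control three bad events.

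*(i) Some $L_t$ exceeds $8$.* We have $L_\sigma=1$. By Bayes' rule,
$$\frac{L_{t+1}}{L_t}=\frac{\Pr[G_{t+1}\mid\sigma,z^{<\sigma},G_t]}{\Pr[G_{t+1}\mid\sigma,z^{\le t},G_t]}.\tag{13}$$
So $(L_t)_{t\ge\sigma}$ is a nonnegative supermartingale, and $\Pr'[\max_tL_t>8]\le1/8$.

*(ii) $L_T$ is small.* Let $X_t=(\sigma,z^{\le t})$ if $\sigma\le t$, and $X_t=\bot$ otherwise. By (13) and the chain rule,
$$\mathbb E\big[\mathbf 1_{\sigma<\infty}\ln(1/L_T)\big]\le\sum_tI(X_t;G_{t+1}\mid G_t).$$

Define $\bar X_t$ in the same way from a fresh marked row, using $m^t$ in place of $\sigma$. By (10), the laws of $(X_t,G_{t+1})$ and $(\bar X_t,G_{t+1})$ are within $T^{O(1)}\sqrt\zeta$ in total variation. Both $X_t$ and $\bar X_t$ have size $O(T)$. By continuity of conditional entropy, replacing $X_t$ by $\bar X_t$ changes the sum by $o(1)$.

Since $\bar X_t$ is a function of $y^{\le t}$, the sum is at most $A(k)+o(1)\le30\kappa\ln T$. Also $\mathbb E'(\ln L_T)_+\le\mathbb E'L_T\le1$. Therefore
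$$\mathbb E'\big(\ln(1/L_T)\big)_+\le30\kappa\ln T/\alpha+1=0.003\ln T+1 .$$
For large $T$, Markov's inequality gives $\Pr'[L_T<T^{-0.03}]\le1/8$.

*(iii) Some $J_t$ exceeds its cutoff.* The expected increments of $\ln J_t$ are the nonnegative divergences $\mathrm{KL}(C_t\|r_t)$. By (4) and (5),
$$\sum_t\mathbb E\big[\mathbf 1_{\sigma\le t}\,\mathrm{KL}(C_t\|r_t)\big]\le\mathbb E[-\ln r(z)]-H(z\mid\sigma,G_T)\le\Delta+1+\ln(T+1).$$
Let $J$ be the value of $J_t$ stopped at the first crossing of the cutoff. Since $1/J_t$ is a supermartingale, the negative part of $\ln J$ has mean at most $1$. So $\mathbb E'(\ln J)_+=O(\Delta/\alpha)$, and a crossing has probability $O(\Delta/(\alpha T^{0.85}))=o(1)$.

With $\Pr'$-probability at least $1/2$, none of the three events occurs. Hence $\mathbb E'\rho_T\ge T^{-0.03}/16\ge T^{-0.05}$. This proves the claim and Proposition 6. ∎

## 5. Proof of Theorem 2(a)

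A marginal reads few positions. Our sampler keeps a hidden row that it may revise, and we show that the positions read by the query are unlikely to change after release.

We first need a way to make a mixture of distributions insensitive to one row.

**Lemma 7.** Let $S$ have a law $P_D$ that changes by at most $\vartheta$ in total variation between neighboring datasets. For each $S$, let $p_S$ be a distribution on a set of at most $2^T$ points. Let $M=2e^d$ with $1\le d\le 2^T$, and suppose $\vartheta\le1/M$. There is a joint law $\Gamma_D(S,v)$ with these properties.

(i) It is within $(I_D+2)/d$ of $P_D(S)p_S(v)$ in total variation, where $I_D=I(S;v)$ under the latter law.

(ii) For each $v$ and each function $g$ with values in $[g_0,1]$, the logarithm of $\sum_S\Gamma_D(S,v)g(S)$ changes by $O(\vartheta M(T+1/g_0))$ between neighbors.

*Proof.* Put $p'_S=p_S+4^{-T}$. Let $x_h(v)$ be the upper $h$-quantile of $p'_S(v)$ under $P_D$. Define
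$$\ln\theta(v)=M\int_{1/M}^{2/M}\ln x_h(v)\,dh,\qquad\Gamma_D(S,v)\propto P_D(S)\min\{p'_S(v),\theta(v)\}.$$
Then $P_D[p'_S(v)>\theta(v)]\le2/M$ and $P_D[p'_S(v)\ge\theta(v)]\ge1/M$.

For (i), the clipping event has probability at most $e^{-d}$ when $S$ and $v$ are independent. By data processing, it has probability at most $(I_D+\ln2)/d$ under $P_D(S)p_S(v)$. The added floor has total mass at most $2^{-T}\le1/d$.

For (ii), the quantiles of neighboring datasets interlace after shifting $h$ by $\vartheta$. Their logarithms lie in an interval of length $O(T)$. So $\ln\theta(v)$ changes by $O(\vartheta MT)$.

For fixed $\theta$, the unnormalized sum is at least $g_0\theta(v)/M$, and changing $P_D$ changes it by at most $\vartheta\theta(v)$. The normalizing constant is a sum of such terms with $g=1$. ∎

### 5.1 Panels with attrition

Put $\ell=\lceil\sqrt T\rceil$, $L=\lceil\ln T\rceil$ and $d=C\sqrt T$, where $C$ is a large constant. Pad the horizon and divide it into $R=\lceil T/(\ell L)\rceil$ *epochs*, each consisting of $L$ *blocks* of $\ell$ bits.

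Draw $X$ uniformly from $[0,d]$, and set
$$\eta=T^{-20},\qquad k_i=\lfloor e^XT^{100(R-i+1)}\rfloor,\qquad K_i=\eta^4k_i .$$
Each $k_i$ is log-uniform of width $d$, and $k_1=2^{O(\sqrt T)}$. All estimates below are averaged over $X$.

Fix epoch $i$. Write a row up to the end of this epoch as $(u,v^1,\dots,v^L)$, where $u$ precedes the epoch.

The epoch's panel $S$ consists of $k_i$ fresh samples from $D$. Each sample has an independent dropout time $\tau\in[L]$ with $\Pr[\tau\ge b]=4^{1-b}$. It reveals $\tau$ and $u$ at the start, reveals $v^1,\dots,v^\tau$ as they arrive, and then shows blanks. Let $G_t$ be the panel at time $t$.

For a fresh row of $D$, define:

- $p_b(v^{\le b}\mid u)$, its posterior given the panel at the end of block $b$;
- $p_b^-$, the same posterior using only the first $\lfloor k_i/2\rfloor$ panel rows;
- $c_b=\prod_t\Pr[z^t\mid z^{<t},G_t]$, where $t$ ranges over block $b$.

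The kernel $c_b$ can be sampled online.

Apply Lemma 5 with $W=(D,q)$, and restrict to the event $\tau=L$, which has probability at least $T^{-1.4}$. For every $t$ in the epoch, this gives
$$\big\|\mu_D^{\le t}-\mathbb E[\mu_D^{\le t}\mid G_t]\big\|_{K_i|G_t}\le T^{-18}.\tag{14}$$
The same holds for the half panel, at level $\eta^4\lfloor k_i/2\rfloor$.

Let $\mu_i$ be the empirical distribution of prefixes through epoch $i$. Define *ideal laws* by $\nu_0=\mu_0$ and $\nu_i=\mathbb E_S[p_L]\,\nu_{i-1}$, where $\mathbb E_S$ is taken given $D$ and $X$.

We have $p_L\,\mathbb E[\mu_{i-1}\mid S]=\mathbb E[\mu_i\mid S]$ and $K_{i-1}\ge K_i+\mathrm{size}(S)$. Two uses of (14) therefore give
$$\|\nu_i-\mu_i\|_{K_i}\le\|\nu_{i-1}-\mu_{i-1}\|_{K_{i-1}}+2T^{-18}\le 2iT^{-18}\le T^{-17}.\tag{15}$$

### 5.2 Two estimates

For $a\le b$, let $\Delta_{a,b}(u,S)$ be the total variation distance between the marginals of $p_{b-1}c_b$ and $p_b$ on the first $a$ blocks. Also put
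$$\varphi_b(u,S)=\sum_vp_b(v\mid u)\Big(\ln\frac{2p_b(v\mid u)}{p_b^-(v\mid u)+2^{-b\ell}}\Big)_+=O(T).$$

**Lemma 8.** Let $u\sim\nu_{i-1}$. For every event $E$ determined by $q$,
$$\mathbb E[\Delta_{a,b}\mathbf 1_E]\le\Pr[E]\,2^{a-b}\sqrt{\ell/d}+T^{-5},\qquad\mathbb E[\varphi_b\mathbf 1_E]\le\Pr[E]\,(\ell L/d+2)+T^{-5}.$$

*Proof.* By (15), we may take $u$ from a fresh row of $D$, at a cost of $O(T^{-16})$. First let $E$ be the sure event.

Apply Lemma 4 to block $b$. Here $\gamma(1)\le4^{1-b}\ell$, so $\mathbb EA(k_i)\le4^{1-b}\ell/d$.

Let $A_a$ be the corresponding information sum when the fresh row is truncated after block $a$. It is nondecreasing in $a$, and $A=\sum_a\Pr[\tau=a]A_a$. Hence $\mathbb EA_a\le4^{a-b}\ell/d$.

By the chain rule, $A_a$ bounds the expected divergence of $p_b$ from $p_{b-1}c_b$ on the first $a$ blocks. Pinsker's inequality gives the first estimate.

Next, let $h(k)$ be the entropy of $v^{\le b}$ given $u$ and a $k$-row panel at the end of block $b$. Then
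$$\mathbb E\varphi_b\le\mathbb E\big[h(\lfloor k_i/2\rfloor)-h(k_i)\big]+2 .$$
Each decrement of $h$ occurs in this difference with probability at most $1/d$, and $h\le\ell L$. This gives the second estimate.

For general $E$, both arguments apply to the prior conditioned on any value of $q$. It remains to compare the conditioned and unconditioned posteriors.

The query has size $O(w\ln T)$, so (14) applies with $Y=q$. By Markov's inequality, except with probability $O(T^{-8})$, conditioning on $q$ changes every posterior probability of the fresh row's prefixes by a factor $1\pm O(T^{-8})$. This holds for both panels.

Both $\Delta_{a,b}$ and $\varphi_b$ are averages over $v\sim p_b$ of $O(T)$-bounded, $1$-Lipschitz functions of a log likelihood ratio built from $O(T)$ such probabilities. By (14), we can replace this $v$ by the fresh row's own blocks. We can then replace the posteriors by their conditioned versions. The total cost is $O(T^{-7})$. ∎

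### 5.3 The sampler

Fix $D$, $X$ and the hidden prefix $u$. Apply Lemma 7 to $p_b$, with $\vartheta=k_i/n$. Call the resulting joint law $\Gamma_b$, and its $v$-marginal $\tilde p_b$. Both depend on $D$'s future only through the panel's unrevealed entries, so panel indices can be drawn from $\Gamma_b$ at the end of block $b$. Let $\Gamma_0$ be the ordinary law of the panel.

The two halves $S_1,S_2$ of the panel are independent given $D$. So, for $v\sim p_b$,
$$I(v;S)\le I(v;S_1\mid S_2)+I(v;S_2\mid S_1)\le2\,\mathbb E_S\varphi_b .$$
The last step compares $p_b$ with the distribution $(p_b^-+2^{-b\ell})/2$ and uses symmetry of the panel rows. The error in Lemma 7(i) is therefore at most
$$e_b=(2\,\mathbb E_S\varphi_b+2)/d,\qquad e_0=0.$$

Before block $b$, the hidden string $v^{<b}$ has law $\tilde p_{b-1}$. The sampler takes two steps.

1. **Release.** Draw panel indices and dropout times from $\Gamma_{b-1}(\cdot\mid v^{<b})$. Release block $b$ online using $c_b$, except that with probability $\eta$ release a uniform block. Append the block to the hidden string.
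2. **Revise.** Change the hidden string to one with law $\tilde p_b$, using the following coupling.

Couple the two laws block by block. While the prefixes agree, let $p,p'$ be the conditional laws of the next block. Put mass $(1-\eta)\min(p,p')$ on the diagonal, and couple the remainders independently. After the first disagreement, continue independently.

At the end of the epoch, append the hidden string to $u$.

**Privacy.** Apply Lemma 7(ii) with $g_0=\eta2^{-\ell}$. The logarithms of all the hidden-string probabilities above, and of their conditionals, have sensitivity at most $T^{O(1)}2^\ell e^dk_1/n$.

Each remainder $p-(1-\eta)\min(p,p')$ is at least $\eta p$. So the coupling loses only a further polynomial factor. The probability of a full sequence of hidden strings is a product and quotient of polynomially many such terms, and this sequence determines the output. The sampler is therefore $\varepsilon_0$-DP for $n\ge2^{O(\sqrt T)}/\varepsilon_0$.

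**Accuracy.** Couple the hidden row, epoch by epoch, to a row with the ideal laws $\nu_i$. By Lemma 8, the two ever differ with probability at most
$$\sum_i\mathbb E\,e_L=O(T/d^2+R/d).$$

Now consider a revision after block $b$. The probability that its first disagreement is in block $a'$ is at most $\eta$ plus twice the distance between the two marginals on the first $a'$ blocks. This is at most
$$2\,\mathbb E_S\Delta_{a',b}+2e_{b-1}+2e_b+3\eta .$$
The released block $a$ can differ from its final hidden value only if such a disagreement occurs with $a'\le a\le b$. Note that $\sum_{a'\le a\le b}2^{a'-b}\le4$.

Until the hidden and ideal rows differ, the law of $u$ is dominated by $\nu_{i-1}$. Apply Lemma 8 with $E$ the event that $q$ reads block $a$ of epoch $i$, and sum over $i$ and $a$. The probabilities of these events sum to at most $w$. So revisions affect the query with probability at most $8w\sqrt{\ell/d}+o(1)$.

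By (15), the ideal row has bias at most $T^{-17}$. The total bias is therefore
$$O\big(C^{-2}+wC^{-1/2}\big)+o(1).$$
For large $C$ and $T$ this gives (3), proving Theorem 2(a). ∎

## References

- [AHIV17] Ames, Hazay, Ishai, Venkitasubramaniam. Ligero: lightweight sublinear arguments without a trusted setup. CCS 2017.
- [AW09] Aaronson, Wigderson. Algebrization: a new barrier in complexity theory. ACM TOCT, 2009.
- [BDL26] Bairaktari, Dahl, Larsen. The binary tree mechanism is optimal for differentially private continual counting. arXiv:2607.00876.
- [BGNZ24] Bun, Gaboardi, Neunhoeffer, Zhang. Continual release of differentially private synthetic data from longitudinal data collections. Proc. ACM Manag. Data, 2024.
- [BLR08] Blum, Ligett, Roth. A learning theory approach to non-interactive database privacy. STOC 2008.
- [BS08] Ben-Sasson, Sudan. Short PCPs with polylog query complexity. SIAM J. Comput., 2008.
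- [BUV14] Bun, Ullman, Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC 2014.
- [CFLS97] Condon, Feigenbaum, Lund, Shor. Random debaters and the hardness of approximating stochastic functions. SIAM J. Comput., 1997.
- [Din07] Dinur. The PCP theorem by gap amplification. JACM, 2007. See also Goldreich and Meir, Bridging a small gap in the gap amplification of assignment testers.
- [DNRRV09] Dwork, Naor, Reingold, Rothblum, Vadhan. On the complexity of differentially private data release. STOC 2009.
- [FK99] Frieze, Kannan. Quick approximation to matrices and applications. Combinatorica, 1999.
- [GJS76] Garey, Johnson, Stockmeyer. Some simplified NP-complete graph problems. Theoret. Comput. Sci., 1976.
- [Han78] Han. Nonnegative entropy measures of multivariate symmetric correlations. Inform. Control, 1978.
- [HL26] Harrison, Leeman. Tight lower bounds for differentially private continual counting. arXiv:2609.17650.
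- [HT10] Hardt, Talwar. On the geometry of differential privacy. STOC 2010.
- [HVZ24] He, Vershynin, Zhu. Online differentially private synthetic data generation. arXiv:2402.08012.
- [LFKN92] Lund, Fortnow, Karloff, Nisan. Algebraic methods for interactive proof systems. JACM, 1992.
- [Mon08] Montanari. Estimating random variables from random sparse observations. Eur. Trans. Telecommun., 2008.
- [MT07] McSherry, Talwar. Mechanism design via differential privacy. FOCS 2007.
- [Raz05] Raz. Quantum information and the PCP theorem. FOCS 2005.
- [RT12] Raghavendra, Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
- [RTTV08] Reingold, Trevisan, Tulsiani, Vadhan. Dense subsets of pseudorandom sets. FOCS 2008.
- [RVW13] Rothblum, Vadhan, Wigderson. Interactive proofs of proximity. STOC 2013.
- [Spi96] Spielman. Linear-time encodable and decodable error-correcting codes. IEEE Trans. Inf. Theory, 1996.
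- [UV11] Ullman, Vadhan. PCPs and the hardness of generating private synthetic data. TCC 2011.
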